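\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{Q}[equation]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\Po}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\br}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\oi}{\mathrm i}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Dichotomy and conformal measures]{Dichotomy and conformal measures for Zariski dense discrete subgroups}
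\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga$ be a Zariski dense discrete subgroup of a connected semisimple real algebraic group $G$. Suppose that its limit set $\La$ is not a product, as is always the case when $G$ is simple. We show that every conformal measure with divergent Poincar\'e series is supported on $\La$. If $\La$ is not the whole Furstenberg boundary, we prove the Hopf-Tsuji-Sullivan dichotomy for the maximal diagonal action, with uniqueness of the measure in the divergent case, for an explicit cone of dimensions. This cone contains all dimensions if $G=\SL_3(\br)$, or if $\La$ contains no circle. No Anosov, regularity or antipodality hypothesis is made. We also show that the dichotomy fails for a three-generated Zariski dense discrete subgroup of $\SL_3(\br)\times\SL_3(\br)$.
\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a connected semisimple real algebraic group. For a Zariski dense Borel Anosov subgroup of $G$, Lee and Oh \cite{LO} proved a Hopf-Tsuji-Sullivan dichotomy for the maximal diagonal action. They deduced that a conformal measure of critical dimension lives on the limit set and is unique. Here we study these statements for an arbitrary Zariski dense discrete subgroup $\Ga<G$. They are false in this generality, but they can fail only if the limit set has a very special shape.

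Fix a minimal parabolic subgroup $P=MAN$ and a compatible Cartan decomposition $G=KA^+K$, where $A^+=\exp\fa^+$. Let $\mu:G\to\fa^+$ be the Cartan projection, $\Pi$ the set of simple roots, $W$ the Weyl group, $w_0$ its longest element and $\oi=-\Ad_{w_0}$ the opposition involution. Let $\F=G/P$, and let $\sigma:G\times\F\to\fa$ be the Iwasawa cocycle, so that $gk\in K\exp(\sigma(g,kP))N$ for $k\in K$. A Borel probability measure $\nu$ on $\F$ is \emph{$(\Ga,\psi)$-conformal}, or conformal of dimension $\psi\in\fa^*$, if
$$\nu(\ga E)=\int_E e^{-\psi(\sigma(\ga,\xi))}\,d\nu(\xi)$$
for all $\ga\in\Ga$ and all Borel sets $E$. The associated Poincar\'e series is
$$\Po_\Ga(\psi)=\sum_{\ga\in\Ga}e^{-\psi(\mu(\ga))}.$$
The limit set $\La\subset\F$ is the unique $\Ga$-minimal set. The conical limit set $\La_c$ consists of those $gP$ for which $\Ga ga_n$ is bounded in $\Ga\backslash G$ for some sequence $a_n\to\infty$ in $A^+$.

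\subsection*{Supports of conformal measures}
We say that $\La$ is a \emph{product} if $G$ is an almost direct product of two non-compact normal subgroups and $\La=\La'\times\La''$ in the resulting decomposition $\F=\F'\times\F''$. This never happens when $G$ is simple.

\begin{thm}\label{supp}
Let $\Ga<G$ be a Zariski dense discrete subgroup whose limit set is not a product, and let $\psi\in\fa^*$. If $\Po_\Ga(\psi)=\infty$, then every $(\Ga,\psi)$-conformal measure is supported on $\La$.
\end{thm}

Products must be excluded. For the product of a Schottky group and a cocompact lattice in $\SL_2(\br)\times\SL_2(\br)$, the Lebesgue measure is conformal with divergent Poincar\'e series, and $\La$ is a null set.

\subsection*{The dichotomy without transversality}
For $\alpha\in\Pi$, the space $\F$ fibers over the flag variety of type $\Pi-\{\alpha\}$, and the fibers are spheres of positive dimension. We call $\La$ \emph{$\alpha$-saturated} if it is a union of such fibers. Set
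$$\theta_\Ga=\Pi-\{\alpha\in\Pi:\La\text{ is both $\alpha$-saturated and $\oi\alpha$-saturated}\}.$$
Let $\F^{(2)}\simeq G/AM$ be the set of transverse pairs in $\F\times\F$. Given conformal measures $\nu$ and $\check\nu$ of dimensions $\psi$ and $\psi\circ\oi$, the restriction of $\nu\otimes\check\nu$ to $\F^{(2)}$ is equivalent to a $\Ga$-invariant Radon measure. This induces the $A$-invariant Bowen-Margulis-Sullivan measure $\mathsf m_{\nu,\check\nu}$ on $\Ga\backslash G/M$.

\begin{thm}[Dichotomy]\label{main}
Let $\Ga<G$ be a Zariski dense discrete subgroup whose limit set is neither $\F$ nor a product. Let $\psi\in\fa^*$ satisfy $\langle\psi,\alpha\rangle\le0$ for all $\alpha\in\Pi-\theta_\Ga$, and let $\nu$ be a $(\Ga,\psi)$-conformal measure.
\begin{enumerate}
\item If $\Po_\Ga(\psi)=\infty$, then $\nu$ is the only $(\Ga,\psi)$-conformal measure on $\F$, and $\nu(\La\cap\La_c)=1$. For any $(\Ga,\psi\circ\oi)$-conformal measure $\check\nu$, the $\Ga$-action on $(\F^{(2)},\nu\otimes\check\nu)$ and the $A$-action on $(\Ga\backslash G/M,\mathsf m_{\nu,\check\nu})$ are ergodic and completely conservative.
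\item If $\Po_\Ga(\psi)<\infty$, then $\nu(\La_c)=0$. For any $(\Ga,\psi\circ\oi)$-conformal measure $\check\nu$, these two actions are neither ergodic nor completely conservative.
\end{enumerate}
\end{thm}

The condition on $\psi$ is empty when $\theta_\Ga=\Pi$.

\begin{cor}\label{cor}
Let $\Ga<G$ be Zariski dense and discrete. The conclusions of Theorem \ref{main} hold for every $\psi\in\fa^*$ in each of the following cases:
\begin{enumerate}
\item $G=\SL_3(\br)$ and $\La\ne\F$;
\item $G$ is simple and $\La$ contains no circle;
\item some point of $\La$ is transverse to all other points of $\La$.
\end{enumerate}
\end{cor}

A Borel Anosov subgroup satisfies (3) and $\La=\La_c$, and the dimension of a conformal measure is then critical exactly when the Poincar\'e series diverges. Thus Corollary \ref{cor} contains \cite[Thm. 1.1]{LO}.

\begin{rmk}
The dichotomy was developed on partial flag varieties by Sambarino \cite{Sa} for $\theta$-Anosov subgroups, and by Canary-Zhang-Zimmer \cite{CZZ} and Kim-Oh-Wang \cite{KOW} for $\theta$-transverse subgroups. The closest earlier work is that of Kim and Zimmer \cite{KZ1,KZ2}. They obtain uniqueness on $\F$ and ergodicity on $\Ga\backslash G/M$ for $\theta$-transverse subgroups, when $\langle\psi,\alpha\rangle=0$ for all $\alpha\notin\theta$.

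Transversality requires that $\alpha(\mu(\ga))\to\infty$ as $\ga\to\infty$ for all $\alpha\in\theta$, and that distinct limit points of type $\theta\cup\oi\theta$ be transverse. We assume neither. For example, large powers of $\operatorname{diag}(2,2,1/4)$ and of a generic loxodromic element generate a ping-pong subgroup of $\SL_3(\br)$ which satisfies Corollary \ref{cor}(1) and is not $\theta$-transverse for any $\theta$. The version that we actually prove, Theorem \ref{gen}, also applies to every Zariski dense $\theta$-transverse subgroup, with $\langle\psi,\alpha\rangle\le0$ in place of $\langle\psi,\alpha\rangle=0$.

For general Zariski dense subgroups, Burger-Landesberg-Lee-Oh \cite{BLLO} proved a dichotomy for one-parameter flows, which involves directional Poincar\'e series rather than $\Po_\Ga(\psi)$. For the existence of conformal measures, see \cite{Q1,KZ2}.
\end{rmk}

\subsection*{Failure of the dichotomy in general}
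The central implication in \cite{LO} is that divergence forces $\nu(\La_c)>0$. It does not extend to all Zariski dense discrete subgroups, even finitely generated ones.

\begin{thm}\label{counter}
There exist a Zariski dense discrete subgroup $\Ga<\SL_3(\br)\times\SL_3(\br)$ generated by three elements, a linear form $\psi$, and a $(\Ga,\psi)$-conformal measure $\nu$ supported on $\La$, such that
$$\Po_\Ga(\psi)=\infty\quad\text{and}\quad\nu(\La_c)=0.$$
\end{thm}

\subsection*{Weyl group symmetries}
Write $g^+=gP$ and $g^-=gw_0P$, and set
$$\Om=\{g\in G:g^+,g^-\in\La\},\qquad W_\Ga=\{w\in W:\Om w=\Om\}.$$
Then $W_\Ga$ is a subgroup containing $w_0$. For $\theta\subset\Pi$, let $W_\theta$ be generated by the reflections in the roots of $\Pi-\theta$. The following rigidity theorem is our substitute for antipodality.

\begin{thm}\label{rigid}
If $\Ga<G$ is Zariski dense and $\La$ is not a product, then
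$$W_\Ga\subset W_{\theta_\Ga}\cup w_0W_{\theta_\Ga}.$$
\end{thm}

This is in the spirit of the theorems of Kleiner-Leeb \cite{KL} and Quint \cite{Q2} on convex cocompact subgroups, and of Fr\k{a}czyk-Lee \cite{FL} on finite Bowen-Margulis-Sullivan measures, but it needs no compactness or finiteness. An element of $W_\Ga$ gives $\La$ a family of local product structures. Comparing nearby ones produces vector fields tangent to $\La$, much as flows arise from non-discrete pseudogroups (cf. \cite{LR}).

Lee and Oh exploit the fact that, for an Anosov subgroup, a flat with endpoints in $\La$ recurs only in two opposite Weyl chambers. Theorem \ref{rigid} gives a form of this property near the flat of one well chosen loxodromic element, and we show that this suffices. That element plays the role of the rank one or contracting elements in \cite{Li,Ya,Co}. Instead of estimating correlations, we bound the multiplicity of the translates of an exceptional set, following a rank one idea of Tukia \cite{Tu}.

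One case is left open for simple groups. Note that $\La=\F$ does not force $\Ga$ to be a lattice, by Dey and Hurtado \cite{DH}.

\begin{Q}
Let $G$ be simple of rank at least $2$. Does $\Po_\Ga(\psi)=\infty$ imply that there is at most one $(\Ga,\psi)$-conformal measure when $\La=\F$, or when $\langle\psi,\alpha\rangle>0$ for some $\alpha\notin\theta_\Ga$?
\end{Q}

\subsection*{Organization}
Section 2 fixes notation and states the general form of the dichotomy. Theorem \ref{rigid} is proved in Section 3, and used in Section 4 to control overlaps of shadows. Section 5 contains the proof of Theorem \ref{supp} and of uniqueness, and Section 6 completes the proof of Theorem \ref{main}. Theorem \ref{counter} is proved in Section 7.

\section{Preliminaries}
We write $x\approx y$ if $x-y$ is bounded, $x\ll y$ if $x\le Cy$, and $x\asymp y$ if $x\ll y\ll x$. Unless stated otherwise, the constants may depend on all fixed data, but not on varying group elements, points or sets. Put $\wp(\ga)=e^{-\psi(\mu(\ga))}$.

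Let $N^-=w_0Nw_0^{-1}$ and $P^-=MAN^-$. We denote by $N_\e$ and $N_\e^-$ the exponentials of the open $\e$-balls in the corresponding Lie algebras, for the $K$-invariant norm given by the Cartan involution. For $a\in A^+M$ we have $a^{-1}N_\e a\subset N_\e$ and $aN^-_\e a^{-1}\subset N^-_\e$. A sequence $g_n$ tends to infinity \emph{$\theta$-regularly} if $\alpha(\mu(g_n))\to\infty$ for all $\alpha\in\theta$, and \emph{regularly} if this holds with $\theta=\Pi$. An element is loxodromic if it is conjugate into $(\operatorname{int}A^+)M$.

\subsection*{Limit sets}
Let $\Ga<G$ be Zariski dense, and put $\La^{(2)}=(\La\times\La)\cap\F^{(2)}\simeq\Om/AM$. Since $\La$ is the unique minimal set, it lies in every orbit closure and in the support of every conformal measure.

\begin{lem}\label{limit}
\begin{enumerate}
\item Every non-empty open subset of $\La$ is Zariski dense in $\F$.
\item The pairs of attracting and repelling points of loxodromic elements of $\Ga$ are dense in $\La\times\La$.
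\item A proper closed $\Ga$-invariant subset of $\La^{(2)}$ is nowhere dense.
\item If $g_na_nm_nh_n^{-1}\in\Ga$, where $g_n\to g$, $h_n\to h$, $m_n\in M$ and $a_n\to\infty$ regularly in $A^+$, then $g^+,h^-\in\La$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1) and (2), see \cite[\S3.6]{Ben}. Let $U_1,V_1,U_2,V_2\subset\La$ be non-empty and open. Choose a loxodromic $\ga\in\Ga$ with attracting point in $U_2$ and repelling point in $V_1$. For generic $\xi\in U_1$, $\eta\in V_2$ and large $n$, the point $(\xi,\ga^{-n}\eta)$ lies in $U_1\times V_1$ and is sent by $\ga^n$ into $U_2\times V_2$. This gives (3). In (4), the images of a point of $\La$ transverse to $h^-$ converge to $g^+$. The inverses give $h^-\in\La$ in the same way.
\end{proof}

\subsection*{Shadows}
Let $\theta\subset\Pi$. Set $P_\theta=PW_\theta P$, and let $\pi:\F\to G/P_\theta$ be the projection. Let $\Phi^+$ be the set of positive roots, and $\Phi_\theta$ the set of those outside the span of $\Pi-\theta$. The set $\Phi_\theta$ is $W_\theta$-invariant, and
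\begin{equation}\label{cone}
W_\theta\,\fa^+=\{v\in\fa:\beta(v)\ge0\text{ for all }\beta\in\Phi_\theta\}.
\end{equation}

For each $\alpha\in\Pi$ we use the Tits representation of $G$, whose highest weight $\omega_\alpha$ is a positive multiple of the fundamental weight (see \cite[Ch. 6]{BQ}). It has a Euclidean norm and a unit highest weight vector $e_\alpha$, whose line has stabilizer $P_{\{\alpha\}}$, such that
$$\omega_\alpha(\mu(g))=\log\|g\|,\qquad\omega_\alpha(\sigma(g,kP))=\log\|gke_\alpha\|.$$
The ratio of the two largest singular values of $g$ is $e^{\alpha(\mu(g))}$. The $W_\theta$-invariant form
$$\tau=\sum_{\beta\in\Phi_\theta}\beta$$
is a linear combination of the $\omega_\alpha$, $\alpha\in\theta$, with positive coefficients.

Put $b_\xi(g)=\sigma(g,g^{-1}\xi)$. Then
\begin{equation}\label{bus}
b_\xi(gh)=b_\xi(g)+b_{g^{-1}\xi}(h),\qquad\omega_\alpha(b_\xi(g))\le\omega_\alpha(\mu(g))\quad(\alpha\in\Pi).
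\end{equation}
For $r>0$, define the shadow
$$O_r(g)=\{\xi\in\F:\tau(b_\xi(g))>\tau(\mu(g))-r\}.$$
We call $\psi$ \emph{$\theta$-admissible} if $\langle\psi,\alpha\rangle\le0$ for all $\alpha\in\Pi-\theta$.

\begin{lem}\label{shadow}
\begin{enumerate}
\item The set $O_r(g)$ is a union of fibers of $\pi$. If $g_n\to\infty$ $\theta$-regularly, then $\diam\pi(O_r(g_n))\to0$.
\item For each $f\in G$ there is $C>0$ with $O_r(g)\subset O_{r+C}(gf)$ for all $g$ and $r$.
\item If $\psi$ is $\theta$-admissible and $\nu$ is $(\Ga,\psi)$-conformal, then for all $\ga\in\Ga$ and all Borel $E\subset\F$,
$$\nu(E\cap O_r(\ga))\ll_r\wp(\ga)\,\nu(\ga^{-1}E).$$
\end{enumerate}
\end{lem}
\begin{proof}
The number $\tau(b_\xi(g))$ depends only on $\pi(\xi)$. By \eqref{bus}, on $O_r(g)$ we have $\omega_\alpha(b_\xi(g))\approx\omega_\alpha(\mu(g))$ for $\alpha\in\theta$. So if $g\in kA^+K$, the line corresponding to $\xi$ makes an angle $\ll_re^{-\alpha(\mu(g))}$ with $ke_\alpha$. This proves (1). Claim (2) follows from \eqref{bus} and $\mu(gf)\approx\mu(g)$.

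For (3), write $\psi=\sum c_\alpha\omega_\alpha$, so that $c_\alpha\le0$ for $\alpha\notin\theta$. The estimate above for $\alpha\in\theta$, and \eqref{bus} for $\alpha\notin\theta$, show that $\psi(b_\xi(\ga))-\psi(\mu(\ga))$ is bounded below on $O_r(\ga)$. Now use conformality.
\end{proof}

Here is the general form of the dichotomy.

\begin{thm}\label{gen}
Let $\Ga<G$ be Zariski dense and discrete, and let $\theta=\oi\theta$ be a non-empty subset of $\Pi$. Suppose that
\begin{equation}\tag{H}\label{H}
W_\Ga\subset W_\theta\cup w_0W_\theta,\quad\text{and}\quad\tau(\mu(\ga))\to\infty\text{ as }\ga\to\infty\text{ in }\Ga.
\end{equation}
Then the conclusions of Theorem \ref{main} hold for every $\theta$-admissible $\psi$.
\end{thm}

Every Zariski dense $\theta$-transverse subgroup satisfies \eqref{H}. Indeed, for $g\in\Om$ and $w\in W_\Ga$, the limit points $gwP_\theta$ and $gP_\theta$ are then equal or transverse.

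\section{Weyl group symmetries of the limit set}
In this section we prove Theorem \ref{rigid}. Let $\tilde\La=\{g\in G:g^+\in\La\}$. The group $\{q\in G:\tilde\La q=\tilde\La\}$ contains $P$, so it equals $P_{\theta_0}$ for some $\theta_0\subset\Pi$. The set $\La$ is $\alpha$-saturated exactly when $\alpha\notin\theta_0$, and hence
$$\theta_\Ga=\theta_0\cup\oi\theta_0.$$
Let $\pi_0:\F\to G/P_{\theta_0}$ be the projection, so that $\La=\pi_0^{-1}\pi_0(\La)$. After conjugating $\Ga$, we may assume $e^+\in\La$. Let $U=Ne^-$ be the open cell, which we identify with $\fn=\operatorname{Lie}N$.

A \emph{conormal} of a closed subset $C$ of a manifold is a covector $d\varphi_x$, where $x\in C$, $\varphi$ is smooth near $x$, and $\varphi|_C$ has a local maximum at $x$. We use Bony's theorem \cite[Thm. 2.1]{Bo}: a smooth vector field annihilated by all conormals of $C$ has a flow which preserves $C$.

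\begin{lem}\label{tangent}
Let $X$ be a polynomial vector field on $U$ which is annihilated by all conormals of $\La$ at points of $U$. Then $d\pi_0(X)=0$.
\end{lem}
\begin{proof}
Let $\mathcal N\subset T^*\F$ be the Zariski closure of the set of conormals of $\La$. It is $\Ga$-invariant, hence $G$-invariant. The annihilators of its fibers therefore form a $G$-invariant subbundle $\mathcal D\subset T\F$. Annihilating $X$ is a Zariski closed condition on $T^*U$, so $X$ is a section of $\mathcal D$.

Let $Y\in\fg$ project into $\mathcal D_{e^+}\subset\fg/\fp$, and regard $Y$ as a left invariant vector field on $G$. As $\tilde\La$ is the preimage of $\La$ under a submersion, its conormals are pullbacks of conormals of $\La$. So they annihilate $Y$. By Bony's theorem, $\exp(\br Y)\subset P_{\theta_0}$. Thus $\mathcal D\subset\ker d\pi_0$.
\end{proof}

Fix $w\in W_\Ga$, and set $N_1=N\cap wNw^{-1}$ and $N_2=N\cap wN^-w^{-1}$. The product maps $N_1\times N_2\to N$ and $N_2\times N_1\to N$ are isomorphisms of varieties. Hence $U\simeq N\simeq N/N_1\times N/N_2$. In these coordinates, define a polynomial map
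$$c:U\times U\to U,\qquad c\big((x,y),(x',y')\big)=(x,y').$$
It is $P$-equivariant, and
\begin{equation}\label{corner}
c\big(c(\eta,\eta'),c(\eta',\eta)\big)=\eta.
\end{equation}
For $g\in G$, define $c^g$ on $gU\times gU$ by $c^g(\eta,\eta')=g\,c(g^{-1}\eta,g^{-1}\eta')$.

\begin{lem}\label{pres}
If $g^+\in\La$ and $\eta,\eta'\in\La\cap gU$, then $c^g(\eta,\eta')\in\La$.
\end{lem}
\begin{proof}
Write $\eta=(gn)^-$ and $\eta'=(gn')^-$ with $n,n'\in N$. Then $c^g(\eta,\eta')=(gn'')^-$, where $\{n''\}=nN_1\cap n'N_2$. Since $gn,gn'\in\Om$, we have $gnw,gn'w\in\Om$. Now $(gn''w)^+=(gnw)^+$ and $(gn''w)^-=(gn'w)^-$. So $gn''w\in\Om$, and therefore $gn''\in\Om$.
\end{proof}

\begin{prop}\label{equiv}
The rational map $\pi_0\circ c$ is $G$-equivariant.
\end{prop}
\begin{proof}
Let $H$ be the set of $h\in G$ with $\pi_0\circ c^h=\pi_0\circ c$ as rational maps. It is a closed subgroup containing $P$, hence parabolic. Suppose that $H\ne G$. By Lemma \ref{limit}(1), there are points $\xi_k\in\La-H/P$ with $\xi_k\to e^+$. Write $\xi_k=\exp(Y_k)h_kP$, where $h_k\in H$ and $Y_k\to0$ is a non-zero vector in a fixed complement of $\operatorname{Lie}H$. Put $t_k=\|Y_k\|$. We may assume that $Y_k/t_k\to Y\notin\operatorname{Lie}H$.

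Let $c_k=c^{\exp Y_k}$. Then $\pi_0\circ c_k=\pi_0\circ c^{\exp(Y_k)h_k}$. Since $\La=\pi_0^{-1}\pi_0(\La)$, Lemma \ref{pres} shows that $c_k$ maps generic points of $\La\times\La$ into $\La$. By continuity and Lemma \ref{limit}(1), it does so wherever it is defined. Locally uniformly on $U\times U$, we have
$$c_k=c+t_kZ+o(t_k),\qquad\text{where }Z=\tfrac{d}{dt}\big|_{t=0}\,c^{\exp tY}.$$
The map $Z$ is polynomial.

Let $\eta,\eta'\in\La\cap U$, and put $X_{\eta'}(\eta)=Z(c(\eta,\eta'),c(\eta',\eta))$. Applying \eqref{corner} to $c$ and to $c_k$, we get
\begin{align*}
c_k\big(c(\eta,\eta'),c(\eta',\eta)\big)&=\eta+t_kX_{\eta'}(\eta)+o(t_k),\\
c\big(c_k(\eta,\eta'),c_k(\eta',\eta)\big)&=\eta-t_kX_{\eta'}(\eta)+o(t_k).
\end{align*}
Both left sides lie in $\La$. Hence every conormal of $\La$ at $\eta$ annihilates $X_{\eta'}(\eta)$. By Lemma \ref{tangent}, $d\pi_0(X_{\eta'})=0$ on $U$. This holds for $\eta'\in\La\cap U$, and so for all $\eta'\in U$ by Zariski density.

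The map $(\eta,\eta')\mapsto(c(\eta,\eta'),c(\eta',\eta))$ is a bijection of $U\times U$, so $d\pi_0(Z)=0$ identically. This says that $\pi_0\circ c$ carries the vector field induced by $Y$ on $U\times U$ to the one induced by $Y$ on $G/P_{\theta_0}$. It therefore intertwines their local flows, and $\exp(tY)\in H$ for small $t$. This contradicts $Y\notin\operatorname{Lie}H$.
\end{proof}

\subsection*{Proof of Theorem \ref{rigid}}
Let $\mathfrak q=\Ad_{w_0}\operatorname{Lie}P_{\theta_0}$. The roots that do not occur in $\mathfrak q$ are those of $\Phi_{\oi\theta_0}$. At $(e^-,e^-)$, the two partial derivatives of $c$ have images $\fn_2=\operatorname{Lie}N_2$ and $\fn_1=\operatorname{Lie}N_1$. As $P^-$ fixes $e^-$, Proposition \ref{equiv} shows that $\mathfrak q+\fn_1$ and $\mathfrak q+\fn_2$ are $\Ad P^-$-invariant.

Let $\fg_j$ be a non-compact simple factor of $\fg$, with highest root $\beta_j$. The root space of $\beta_j$ is $\fp$-invariant, so the $P^-$-module that it generates is an ideal, namely $\fg_j$. Thus, if $\beta_j\in w\Phi^+$, then $\fg_j\subset\mathfrak q+\fn_1$, and all roots of $\fg_j$ in $\Phi_{\oi\theta_0}$ belong to $w\Phi^+$. Likewise, if $\beta_j\in-w\Phi^+$, they all belong to $-w\Phi^+$.

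Apply this to $w_0ww_0\in W_\Ga$ as well. Since $w_0ww_0\Phi^+=\oi(w\Phi^+)$ and $\oi\beta_j=\beta_j$, the same conclusion holds for $\Phi_{\theta_0}$. So it holds for $\Phi_{\theta_\Ga}=\Phi_{\theta_0}\cup\Phi_{\oi\theta_0}$.

Let $G''$ be the product of the factors with $\beta_j\in-w\Phi^+$, and let $w''$ be its longest Weyl element. We have shown that $\Phi_{\theta_\Ga}\subset w''w\Phi^+$. By \eqref{cone}, $w\in w''W_{\theta_\Ga}$. If $w''\in\{e,w_0\}$, we are done.

Otherwise $G''$ determines a non-trivial decomposition $\F=\F'\times\F''$. For $g\in\Om$ we have $gw\in\tilde\La$, and hence $gw''\in\tilde\La$, because $W_{\theta_\Ga}\subset W_{\theta_0}$. In other words, $(\xi',\eta'')\in\La$ whenever $(\xi',\xi'')$ and $(\eta',\eta'')$ are transverse points of $\La$. Transverse pairs are dense in $\La\times\La$, so $\La$ is a product. \qed

\begin{cor}\label{Hholds}
If $\Ga$ is Zariski dense and discrete, and $\La$ is neither $\F$ nor a product, then \eqref{H} holds for $\theta=\theta_\Ga\neq\emptyset$.
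\end{cor}
\begin{proof}
The set $\theta_0$ contains a root of every non-compact simple factor, since otherwise $\La$ would be $\F$ or a product. So $\Phi_\theta$ contains every $\beta_j$, and $\tau>0$ on $\fa^+-\{0\}$. Together with Theorem \ref{rigid}, this gives \eqref{H}.
\end{proof}

\section{Overlaps of shadows}
In Sections 4--6 we assume that $\Ga$ and $\theta$ are as in Theorem \ref{gen}, and that $\nu$ is a $(\Ga,\psi)$-conformal measure. Admissibility of $\psi$ is assumed only where stated. Note that $\tau\circ\oi=\tau$ and $w_0W_\theta=W_\theta w_0$.

For $w\notin W_\Ga$, the condition $gw\in\Om$ defines a proper closed invariant subset of $\Om/AM$. By Lemma \ref{limit}(2) and (3), the fixed point pair of some loxodromic element $\ga_0\in\Ga$ avoids all these subsets. Conjugating $\Ga$ changes Cartan projections by bounded amounts and conformal measures by bounded densities, so it does not affect our statements. We may thus assume that
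\begin{equation}\label{norm}
\ga_0\in\exp(u_0)M\text{ with }u_0\in\operatorname{int}\fa^+,\qquad w\notin\Om\text{ for all }w\in W-W_\Ga.
\end{equation}

\begin{lem}\label{neck}
There exist a bounded neighborhood $\U$ of $e$ in $G$ and $D>0$ with the following property. Let $\ga=g\exp(v)mh^{-1}\in\Ga$, where $g,h\in\U$, $v\in\fa$ and $m\in M$. Put $[v]=\min_{\beta\in\Phi_\theta}\beta(v)$.
\begin{enumerate}
\item If $\tau(v)\ge D$, then $[v]\ge1$.
\item If $\tau(v)\ge0$, then $\alpha(\mu(\ga))\ge[v]-D$ for all $\alpha\in\theta$.
\item We have $\big|\tau(\mu(\ga))-|\tau(v)|\big|\le D$.
\item If $\tau(v)\ge0$, then $g^+\in O_D(\ga)$. If $\tau(v)\le0$, then $g^-\in O_D(\ga)$.
\end{enumerate}
\end{lem}
\begin{proof}
We first claim that for some neighborhood $\U_0$ and some $D_0$, every such expression with $g,h\in\U_0$ has $[v]\ge-D_0$ or $[-v]\ge-D_0$. If not, there are $\ga_n=g_n\exp(v_n)m_nh_n^{-1}\in\Ga$ and $\beta,\beta'\in\Phi_\theta$ with
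$$g_n,h_n\to e,\qquad\beta(v_n)\to-\infty,\qquad\beta'(v_n)\to+\infty.$$
We may assume that $\delta(v_n)$ converges in $[-\infty,\infty]$ for each root $\delta$. Choose integers $k_n\to\infty$ so slowly that $g_n'=\ga_0^{k_n}g_n\ga_0^{-k_n}\to e$, and that $k_n/\delta(v_n)\to0$ whenever $\delta(v_n)$ is unbounded. Then $v_n+k_nu_0$ tends to infinity regularly in a fixed chamber $w\fa^+$, on whose interior $\beta<0<\beta'$. Moreover,
$$\ga_0^{k_n}\ga_n\in g_n'\exp(v_n+k_nu_0)Mh_n^{-1}.$$
Lemma \ref{limit}(4) gives $w\in\Om$. By \eqref{norm} and \eqref{H}, $w\in W_\theta\cup W_\theta w_0$. But then all roots of $\Phi_\theta$ have the same sign on $w\fa^+$. This proves the claim.

With $D_1=D_0\cdot\#\Phi_\theta$, it follows that
\begin{equation}\label{nearcone}
\tau(v)\ge0\quad\Longrightarrow\quad[v]\ge-D_1.
\end{equation}
Choose $j$ with $[ju_0]\ge D_1+1$, and a bounded neighborhood $\U\subset\U_0\cap\ga_0^j\U_0\ga_0^{-j}$. If $\tau(v)\ge j\tau(u_0)$, then \eqref{nearcone} applies to $\ga_0^{-j}\ga$ and $v-ju_0$, and gives (1).

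Suppose that $\tau(v)\ge0$. By \eqref{nearcone} and \eqref{cone}, $v$ is at bounded distance from $W_\theta\fa^+$. So $\mu(\ga)\approx w'v$ for some $w'\in W_\theta$, which gives (2) and (3). If $\tau(v)\le0$, we get (3) from $\ga^{-1}$. Finally, $b_{g^+}(\ga)\approx v$ and $b_{g^-}(\ga)\approx-\oi v$, so (4) follows from (3) after enlarging $D$.
\end{proof}

For $\e>0$, set
$$B=N_\e^-e^+\subset\F,\qquad\Ga^+=\Ga\cap KA^+N_\e.$$
For $\ga\in\Ga^+$, define $v(\ga)\in\fa^+$ by $\ga\in K\exp(v(\ga))N_\e$. The set $B$ is an open neighborhood of $e^+\in\La$. So $\Ga B=\F$ and $\nu(B)>0$. All that follows is valid for every sufficiently small $\e$.

\begin{lem}\label{aligned}
Let $\ga,\ga'\in\Ga^+$.
\begin{enumerate}
\item For $\xi\in B$, we have $\sigma(\ga,\xi)\approx v(\ga)\approx\mu(\ga)$. In particular, $\nu(\ga E)\asymp\wp(\ga)\nu(E)$ for Borel $E\subset B$.
\item We have $\ga_0B\subset B$, $\ga\ga_0\in\Ga^+$ and $v(\ga\ga_0)=v(\ga)+u_0$.
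\item If $\xi=kP\in\ga B$ with $k\in K$, then $\ga\in k\exp(v(\ga))M\U^{-1}$. If also $\xi\in\ga'B$, then
$$\ga^{-1}\ga'=g\exp\big(v(\ga')-v(\ga)\big)mh^{-1}$$
with $g,h\in\U$, $m\in M$ and $g^+=\ga^{-1}\xi$.
\item For each $T>0$ there is $q(T)$ such that, for any $\xi\in\F$ and any interval $I$ of length $T$, at most $q(T)$ elements $\ga\in\Ga^+$ satisfy $\xi\in\ga B$ and $\tau(v(\ga))\in I$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\ga=k_1an$ with $a=\exp v(\ga)$, and let $y\in N_\e^-$. Then $ny=y'p$, with $y'\in N^-$ and $p\in P$ close to $e$. The element $ay'a^{-1}$ is close to $e$ as well, so it equals $k_2p'$ with $k_2\in K$ and $p'\in AN$ close to $e$. Hence
$$\ga y=k_1k_2\,a\,(a^{-1}p'a)p,$$
where $(a^{-1}p'a)p\in P$ is close to $e$, uniformly in $a$. This proves (1) and the first part of (3). The second part follows from the first. Claim (2) is immediate. Claim (4) follows from (3), Lemma \ref{neck}(3) and the second half of \eqref{H}.
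\end{proof}

The next lemma is of the type introduced in \cite{AMS}.

\begin{lem}\label{finite}
There is a finite set $S\subset\Ga$ such that for any $\ga,\ga'\in\Ga$, some $f\in S$ satisfies $\ga f,\ga'f\in\Ga^+$.
\end{lem}
\begin{proof}
By Zariski density and compactness, there are a finite set $S_0\subset\Ga$ and a compact set $C\subset N^-P$ such that for any $\ell,\ell'\in K$, some $f\in S_0$ has $\ell f,\ell'f\in C$. Suppose that $\ga=ka\ell\in KA^+K$ and $\ell f\in C$. The computation in the previous proof gives $\ga f\in KaC'$, for a fixed compact set $C'\subset P$. For large $j$, we have $C'\ga_0^j\subset MA^+N_\e$. Take $S=S_0\ga_0^j$.
\end{proof}

Using Lemmas \ref{shadow}(2) and \ref{aligned}(1), fix $r\ge D$ such that for all $\ga\in\Ga^+$, $u\in\Ga$ and $f\in S$,
\begin{equation}\label{radius}
\ga B\subset O_r(\ga)\cap O_r(\ga f^{-1}),\qquad O_D(u)\subset O_r(uf).
\end{equation}

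\begin{lem}[Covering lemma]\label{vitali}
Suppose that $\psi$ is $\theta$-admissible. For any $\mathcal G\subset\Ga^+$,
$$\nu\Big(\bigcup_{\ga\in\mathcal G}O_r(\ga)\Big)\ll\sup_{\mathcal G'}\sum_{\ga\in\mathcal G'}\wp(\ga),$$
where $\mathcal G'$ runs over the subsets of $\mathcal G$ for which the sets $\ga B$ are pairwise disjoint.
\end{lem}
\begin{proof}
We may assume that $\mathcal G$ is finite. Go through $\mathcal G$ in increasing order of $\tau(v(\ga))$, and keep $\ga$ if $\ga B$ misses the sets already kept. For each $\ga'\in\mathcal G$ there is then a kept $\ga$ with $\ga B\cap\ga'B\ne\emptyset$ and $\tau(v(\ga))\le\tau(v(\ga'))$. By Lemmas \ref{aligned} and \ref{neck}(3),
$$\tau(\mu(\ga'))\approx\tau(\mu(\ga))+\tau(\mu(\ga^{-1}\ga')).$$
For $\xi\in O_r(\ga')$, \eqref{bus} now gives
$$\tau(b_\xi(\ga))\ge\tau(b_\xi(\ga'))-\tau(\mu(\ga^{-1}\ga'))>\tau(\mu(\ga))-r'$$
with $r'$ a constant. So $O_r(\ga')\subset O_{r'}(\ga)$, and Lemma \ref{shadow}(3) finishes the proof.
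\end{proof}

\section{Poincar\'e series and uniqueness of conformal measures}
In this section we assume that $\Po_\Ga(\psi)=\infty$.

\begin{lem}\label{null}
Let $E\subset B$ be a Borel set such that the sets $\ga E$, $\ga\in\Ga^+$, have bounded multiplicity. Then $\nu(E)=0$.
\end{lem}
\begin{proof}
By Lemma \ref{finite}, $\sum_{\ga\in\Ga^+}\wp(\ga)=\infty$. On the other hand,
$\nu(E)\sum_{\ga\in\Ga^+}\wp(\ga)\ll\sum_{\ga\in\Ga^+}\nu(\ga E)<\infty$.
\end{proof}

\subsection*{Proof of Theorem \ref{supp}}
We may assume that $\La\ne\F$. Then \eqref{H} holds for $\theta=\theta_\Ga$ by Corollary \ref{Hholds}, and $\La=\pi^{-1}\pi(\La)$ because $\theta\supset\theta_0$. As $\Ga B=\F$, it suffices to show that each compact set $E\subset B-\La$ is null.

By Lemma \ref{finite} and \eqref{radius}, every shadow $O_r(u)$, $u\in\Ga$, meets $\La$. By Lemma \ref{shadow}(1), there is thus an integer $R>0$ such that
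\begin{equation}\label{miss}
O_D(u)\cap E=\emptyset\quad\text{whenever }\min_{\alpha\in\theta}\alpha(\mu(u))\ge R-D.
\end{equation}
Suppose that a point $\xi$ lies in more than $Rq(D)$ of the sets $\ga E$, $\ga\in\Ga^+$. By Lemma \ref{aligned}(4), we can choose among these elements $\ga_1,\dots,\ga_{R+1}$ with $\tau(v(\ga_{i+1})-v(\ga_i))\ge D$. By Lemmas \ref{aligned}(3) and \ref{neck}(1), $[v(\ga_{R+1})-v(\ga_1)]\ge R$. Put $u=\ga_1^{-1}\ga_{R+1}$. By Lemma \ref{neck}(2) and (4), $u$ satisfies the condition in \eqref{miss}, and yet $\ga_1^{-1}\xi\in E\cap O_D(u)$. This contradiction shows that Lemma \ref{null} applies to $E$. \qed

\medskip
For the rest of this section, $\psi$ is $\theta$-admissible. Call $u\in\Ga$ \emph{$R$-regular} if $\alpha(\mu(u))\ge R$ for all $\alpha\in\Pi$. Let $\Ga_R^+$ be the set of $R$-regular elements of $\Ga^+$, and put
$$V=\bigcap_{R>0}\ \bigcup_{\ga\in\Ga_R^+}\ga B.$$
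The diameter of $\ga B$, $\ga\in\Ga^+_R$, tends to $0$ uniformly as $R\to\infty$. So $V\subset\La$. By Lemma \ref{aligned}(3), also $V\subset\La_c$.

\begin{prop}\label{conical}
We have $\nu(\Ga V)=1$.
\end{prop}
\begin{proof}
Fix $R>0$. Let $E$ be the set of points of $B$ which lie in no $O_D(u)$ with $u\in\Ga$ $R$-regular. We claim that $\nu(E)=0$.

No root vanishes at $u_0$. So for any $R'$ there is $k$ such that, for every $v\in\fa$, some $j\in\{0,\dots,k\}$ satisfies $|\delta(v-ju_0)|\ge R'$ for all roots $\delta$. Take $R'$ so large that all elements of $\Ga\cap\U\exp(v-ju_0)M\U^{-1}$ are then $R$-regular.

Let $\xi\in\ga\ga_0^kE\cap\ga'\ga_0^kE$ with $\ga,\ga'\in\Ga^+$, and put $v=v(\ga')-v(\ga)$. Suppose that $\tau(v)\ge k\tau(u_0)$. For $0\le j\le k$, Lemma \ref{aligned}(2) gives $\xi\in\ga'\ga_0^{k-j}B$. So Lemma \ref{aligned}(3) applies to
$$u_j'=(\ga\ga_0^k)^{-1}\ga'\ga_0^{k-j},$$
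with the vector $v-ju_0$, on which $\tau\ge0$. By Lemma \ref{neck}(4), the point $(\ga\ga_0^k)^{-1}\xi\in E$ lies in every $O_D(u'_j)$. One of the $u'_j$ is $R$-regular, which is a contradiction. By symmetry, $|\tau(v)|<k\tau(u_0)$. By Lemma \ref{aligned}(4), Lemma \ref{null} applies to $\ga_0^kE$. This proves the claim.

By Lemma \ref{finite} and \eqref{radius}, the shadows $O_r(\ga)$, $\ga\in\Ga_R^+$, therefore cover almost all of $B$, for every $R$. Lemma \ref{vitali} gives
$$\nu(B)\ll\nu\Big(\bigcup_{\ga\in\Ga_R^+}\ga B\Big),$$
with a constant independent of $R$. Hence $\nu(V)>0$. This holds for every $(\Ga,\psi)$-conformal measure. If $\nu(\Ga V)<1$, it would fail for the normalized restriction of $\nu$ to $\F-\Ga V$.
\end{proof}

\begin{prop}\label{unique}
The measure $\nu$ is the only $(\Ga,\psi)$-conformal measure.
\end{prop}
\begin{proof}
We argue as in \cite{Su}. Let $\nu'$ be $(\Ga,\psi)$-conformal, let $E\subset V$ be Borel, and let $Y\supset E$ be open. The sets $\ga B\subset Y$, $\ga\in\Ga^+$, cover $E$. Since $\wp(\ga)\ll\nu'(\ga B)$, Lemma \ref{vitali} gives $\nu(E)\ll\nu'(Y)$. By outer regularity and Proposition \ref{conical}, $\nu$ is absolutely continuous with respect to $\nu'$.

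Thus any two $(\Ga,\psi)$-conformal measures are equivalent. Applying this to restrictions to invariant sets, we see that each is ergodic. The function $d\nu/d\nu'$ is $\Ga$-invariant, hence constant.
\end{proof}

\section{Ergodicity of the $A$-action}
Let $\psi$ be $\theta$-admissible. In the next two lemmas we continue to assume that $\Po_\Ga(\psi)=\infty$.

\begin{lem}\label{density}
Let $E\subset\F$ be Borel. For $\nu$-a.e. $\xi\in E$, we have
$$\nu(B-\ga_n^{-1}E)\to0$$
for every sequence $\ga_n\in\Ga^+$ tending to infinity regularly with $\xi\in\ga_nB$. If $E$ is a union of fibers of $\pi$, the same holds for every sequence $\ga_n\in\Ga^+$ tending to infinity $\theta$-regularly with $\xi\in O_r(\ga_n)$.
\end{lem}
\begin{proof}
Let $\delta>0$, and let $Y\supset E$ be open. In the second case, take $Y$ to be a union of fibers. For $\xi\in E$ and $\ga_n$ as in the statement, $\ga_nB\subset Y$ for large $n$. So the points of $E$ for which the upper limit can exceed $\delta$ are covered by shadows $O_r(\ga)$ with
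$$\ga\in\Ga^+,\qquad\ga B\subset Y,\qquad\delta\wp(\ga)\ll\nu(\ga B-E).$$
By Lemma \ref{vitali}, their union has measure $\ll\delta^{-1}\nu(Y-E)$. This can be made arbitrarily small.
\end{proof}

For transverse subgroups, the second part of the next lemma corresponds to the measurable section constructed in \cite{KZ2}.

\begin{lem}\label{graph}
Every translate of the open cell $N^-e^+$ has full $\nu$-measure. Every Borel subset of $\F$ agrees, up to a null set, with a Borel union of fibers of $\pi$.
\end{lem}
\begin{proof}
Let $Y$ be the complement of a translate of the open cell, and suppose that $\nu(Y)>0$. After translating by $\Ga$, we have $\nu(Y\cap V)>0$. Lemma \ref{density} gives $\ga_n$ with $\nu(B-\ga_n^{-1}Y)\to0$. Write $\ga_n^{-1}Y=k_nY$ with $k_n\in K$, and pass to a subsequence with $k_n\to k$. Then the open set $B-kY$ is null. This is impossible, as it meets $\La$ by Lemma \ref{limit}(1).

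For the second claim, by inner regularity it suffices to show that $\pi_*(\nu|_{E_1})$ and $\pi_*(\nu|_{E_2})$ are mutually singular for disjoint compact sets $E_1,E_2$. Suppose that they are not. After translating both sets by an element of $\Ga$, we find a Borel set $E\subset E_1\cap V$ and $C>0$ with
$$\nu(E)>0,\qquad\pi_*(\nu|_E)\le C\,\pi_*(\nu|_{E_2}).$$
Take $\xi\in E$ and $\ga_n$ as in the first part of Lemma \ref{density}. By Lemma \ref{shadow}, for large $n$,
$$\wp(\ga_n)\ll\nu(E\cap O_r(\ga_n))\le C\nu(E_2\cap O_r(\ga_n))\ll\wp(\ga_n)\,\nu(\ga_n^{-1}E_2).$$
Along a subsequence, however, $\ga_n$ converges to the constant map $\xi\notin E_2$, locally uniformly on a translate of the open cell. By the first claim, $\nu(\ga_n^{-1}E_2)\to0$, a contradiction.
\end{proof}

\subsection*{Proof of Theorem \ref{gen}}
If $\Po_\Ga(\psi)=\infty$, the assertions about $\nu$ are Propositions \ref{conical} and \ref{unique}. If $\Po_\Ga(\psi)<\infty$, then Lemma \ref{shadow}(3) and the Borel-Cantelli lemma show that, for each $r'$, almost every point lies in only finitely many shadows $O_{r'}(\ga)$. Hence $\nu(\La_c)=0$.

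Let $\check\nu$ be $(\Ga,\psi\circ\oi)$-conformal. The form $\psi\circ\oi$ is $\theta$-admissible, and $\Po_\Ga(\psi\circ\oi)=\Po_\Ga(\psi)$. We use two standard facts, valid for any discrete subgroup (see \cite[\S6]{LO}). First, an action preserving a Radon measure is completely conservative if and only if almost every orbit spends infinite time in some compact set. Second, the $\Ga$-action on $\F^{(2)}$ is ergodic, or completely conservative, if and only if the $A$-action on $\Ga\backslash G/M$ is. So we only consider the $\Ga$-action.

Choose a small open neighborhood $Q=Q^+\times Q^-$ of $(e^+,e^-)$ in $\F^{(2)}$, and a section $s:Q\to\U$ of the map $g\mapsto(g^+,g^-)$. A \emph{return} of $x\in Q$ is an element $\ga\in\Ga$ with $\ga^{-1}x\in Q$. It can be written as
$$\ga=s(x)\exp(v(\ga,x))\,m\,s(\ga^{-1}x)^{-1},\qquad v(\ga,x)\in\fa,\ m\in M.$$
So Lemma \ref{neck} applies to returns. Moreover,
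$$v(\ga\ga',x)=v(\ga,x)+v(\ga',\ga^{-1}x).$$

\smallskip\noindent\emph{The convergent case.}
If $\ga$ is a return of $(\xi,\eta)$, then $\xi$ or $\eta$ lies in $O_D(\ga)$. So almost every point of $Q$ has finitely many returns. As $Q$ has positive measure, the action is not completely conservative. If it were ergodic, almost every orbit would be dense in the support of the measure. It would then meet $Q$ infinitely often, because $Q\cap\La^{(2)}$ is infinite. So the action is not ergodic.

\smallskip\noindent\emph{Conservativity in the divergent case.}
Let $(\xi,\eta)\in\F^{(2)}$ with $\xi\in V$. Choose $\ga_i=k_ia_in_i\in\Ga^+$ tending to infinity regularly, with $\xi\in\ga_iB$. Then $k_iP\to\xi$, so $a_i^{-1}k_i^{-1}\eta\to e^-$. Hence $\ga_i^{-1}(\xi,\eta)\in B\times N_{2\e}e^-$ for large $i$. We may take $\e$ so small that this set lies in $Q$. By Proposition \ref{conical}, almost every point of $\F^{(2)}$ is sent into $Q$ by infinitely many elements of $\Ga$. So the action is completely conservative, and $\Ga Q$ is conull.

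\smallskip\noindent\emph{Forward returns.}
Let $Q'\subset Q$ be Borel. For $x\in Q'$, put
$$t(x)=\sup\{\tau(v(\ga,x)):\ga^{-1}x\in Q'\}.$$
We claim that $t=\infty$ almost everywhere on $Q'$. Otherwise $Q''=\{t\le1\}$ has positive measure, since it meets the orbit of each point at which $t$ is finite. Returns from $Q''$ to $Q''$ satisfy $|\tau(v(\ga,x))|\le1$. By Lemma \ref{neck}(3) and \eqref{H}, they lie in a finite subset of $\Ga$. This contradicts conservativity.

\smallskip\noindent\emph{Ergodicity.}
Let $Z\subset\F^{(2)}$ be an invariant Borel set, and put $Z_\eta=\{\xi:(\xi,\eta)\in Z\}$. Then $Z_{\ga\eta}=\ga Z_\eta$. The map $\eta\mapsto1_{Z_\eta}$ takes values in the separable space $L^1(\nu)$. Apply the last claim to the preimages in $Q$ of the members of a countable basis of that space. We find that almost every $x=(\xi,\eta)\in Q$ has returns $u_n$ with
$$\tau(v(u_n,x))\to\infty,\qquad\nu(u_n^{-1}Z_\eta\,\triangle\,Z_\eta)\to0.$$
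Pass to a subsequence on which $\tau(v(u_n,x))$ is positive and increases by at least $D$ at each step. By Lemma \ref{neck} and the cocycle relation, $u_n\to\infty$ $\theta$-regularly and $\xi\in O_D(u_n)$.

Fix a typical $\eta\in Q^-$, and suppose that both $Q^+\cap Z_\eta$ and $Q^+-Z_\eta$ have positive measure. By Lemma \ref{graph}, the second part of Lemma \ref{density} applies to $Z_\eta$ and to its complement. Choose typical points $\xi\in Q^+\cap Z_\eta$ and $\xi'\in Q^+-Z_\eta$, with returns $u_n$ and $u_n'$ as above. By Lemma \ref{finite}, after passing to a subsequence, there is $f\in S$ with $u_nf,u_n'f\in\Ga^+$ for all $n$.

We have $\xi\in O_r(u_nf)$ by \eqref{radius}. So $\nu(B-f^{-1}u_n^{-1}Z_\eta)\to0$, and therefore $\nu(fB-Z_\eta)=0$. In the same way, $\xi'$ gives $\nu(fB\cap Z_\eta)=0$. This contradicts $\nu(fB)>0$.

Thus $1_Z$ agrees almost everywhere on $Q$ with a function of $\eta$ alone. The normalization \eqref{norm} also holds for $w_0^{-1}\Ga w_0$ and $w_0^{-1}\ga_0^{-1}w_0$. So, if $Q$ is small enough, the same argument applies with the two coordinates exchanged, and $1_Z$ is a function of $\xi$ alone. Hence $1_Z$ is almost everywhere constant on $Q$, and so on the conull set $\Ga Q$. \qed

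\begin{rmk}
In the convergent case, the proof gives complete dissipativity on the open set $\Ga Q$, which contains a dense subset of $\La^{(2)}$. We make no claim about its complement.
\end{rmk}

\subsection*{Proofs of Theorem \ref{main} and Corollary \ref{cor}}
The theorem follows from Theorem \ref{gen} and Corollary \ref{Hholds}. In case (1) of the corollary, $\theta_0\ne\emptyset$ and $\oi$ exchanges the two simple roots, so $\theta_\Ga=\Pi$. In case (2), $\La$ is not $\alpha$-saturated for any $\alpha$. Consider case (3) with $G$ of rank at least $2$. If $\La$ were saturated or a product, each of its points would fail to be transverse to some other point of $\La$. So Theorem \ref{main} applies, with $\theta_\Ga=\Pi$. In rank one, \eqref{H} holds trivially for $\theta=\Pi$. \qed

\section{Divergent Poincar\'e series and a null conical limit set}
We now prove Theorem \ref{counter}. The model is a familiar fact about random walks on $\mathbb Z$. A walk with positive drift spends a finite time on the negative half-line, but the expected time is infinite if the negative steps have infinite variance. We obtain the drift from $\psi\ne\psi\circ\oi$, and the heavy tail from a unipotent element. Until the final subsection, all notation refers to $\SL_3(\br)$, with simple roots $\alpha_1,\alpha_2$.

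\subsection*{A free subgroup of $\SL_3(\br)$}
Let $\lambda\in\fa^+$ satisfy $\alpha_1(\lambda)=1$ and $\alpha_2(\lambda)=2$. Choose a regular unipotent element $p_1$ whose fixed flag $x_0$ is transverse to $e^\pm$, and such that all off-diagonal entries of $\log p_1$ are non-zero. Let $B_a$ be the union of two small closed balls around $e^\pm$, and let $B_p$ be a small closed ball around $x_0$. We take them so small that each point of $B_a$ is transverse to each point of $B_p$. For a large integer $L$, put
$$a=\exp(L\lambda),\qquad p=p_1^L,\qquad\Delta=\langle a,p\rangle.$$

For $n,m\ne0$ we have $a^nB_p\subset B_a$ and $p^mB_a\subset B_p$. The Lipschitz constants of these maps are at most $1/2$, and tend to $0$ as $|n|,|m|\to\infty$. So $\Delta$ is free and discrete. The Lie algebra of its Zariski closure contains $\log p$ and is invariant under $\Ad a$, which has distinct eigenvalues different from $1$ on the six root spaces. Hence $\Delta$ is Zariski dense.

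The \emph{syllables} of a reduced word $\ga$ are its maximal subwords of the form $a^n$ or $p^m$. Set $B(\ga)=B_p$ if the last syllable is a power of $a$, and $B(\ga)=B_a$ otherwise. For a single syllable $g$, transversality and the norm formulas of Section 2 show that $\sigma(g,\cdot)\approx\mu(g)$ on $B(g)$, and that $\sigma(g,\cdot)$ is uniformly Lipschitz there. Summing a geometric series, we see that for any word $\ga$ the oscillation of $\sigma(\ga,\cdot)$ on $B(\ga)$ is bounded. Since $B(\ga)$ has non-empty interior, the norm formulas give
\begin{equation}\label{dist}
\sigma(\ga,x)\approx\mu(\ga)\quad\text{for all }x\in B(\ga),
\end{equation}
uniformly in $\ga$ and $L$.

\subsection*{A conformal measure with drift}
For $0<t<3/2$, put
$$\psi_t=(\tfrac32+t)\alpha_1-t\alpha_2,\qquad\kappa=L(\tfrac32-t),\qquad J(g,x)=e^{-\psi_t(\sigma(g,x))}.$$
We have $\mu(p_1^m)\approx(2,0,-2)\log|m|$. So for $n\ge1$ and $m\ne0$, uniformly in $L$ and $t$,
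\begin{equation}\label{weights}
J(a^n,\cdot)\asymp e^{-\kappa n},\qquad J(a^{-n},\cdot)\asymp e^{-L(3+t)n},\qquad J(p^m,\cdot)\asymp(L|m|)^{-3}.
\end{equation}
The first two estimates hold on $B_p$, and the third on $B_a$. Consider the positive operator
$$\mathcal L_tf(x)=\sum_{n,m\ne0}J(a^np^m,x)f(a^np^mx)$$
on $C(B_a)$. By \eqref{weights}, its spectral radius is $\asymp L^{-3}(e^\kappa-1)^{-1}$. By H\"older's inequality it is log-convex in $t$, hence continuous. For large $L$, it is less than $1$ at $t=1/2$, and it tends to infinity as $t\to3/2$. Fix $t$ for which it equals $1$. Then $\kappa\asymp L^{-3}$.

The spectral radius of a positive operator on $C(B_a)$ is an eigenvalue of the adjoint, with a positive eigenvector (Krein-Rutman; see \cite[Appendix]{Sch}). So there is a probability measure $\nu_a$ on $B_a$ with $\mathcal L_t^*\nu_a=\nu_a$. The formula $g\star\rho=g_*(J(g,\cdot)\rho)$ defines an action on finite measures. Put $\nu_p=\sum_{m\ne0}p^m\star\nu_a$, a measure of mass $\asymp\kappa$. Then $\nu_a=\sum_{n\ne0}a^n\star\nu_p$, and
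$$\nu_a+\nu_p=\sum_{n\in\mathbb Z}a^n\star\nu_p=\sum_{m\in\mathbb Z}p^m\star\nu_a$$
is invariant under this action of $\Delta$. Its normalization $\nu_0$ is therefore $(\Delta,\psi_t)$-conformal.

An infinite reduced word $\omega$ with infinitely many syllables determines a limit point $\xi(\omega)$ of $\Delta$. It is the intersection of the nested sets $\ga B(\ga)$, where $\ga$ runs over the prefixes of $\omega$ made of whole syllables. The map $\omega\mapsto\xi(\omega)$ is $\Delta$-equivariant.

Iterating the relations between $\nu_a$ and $\nu_p$, we see that $\nu_a$ is the law of $\xi(\omega)$ for a random word $\omega=a^{n_1}p^{m_1}a^{n_2}p^{m_2}\cdots$. The probability that its first syllables spell $\ga$ is the mass of $\ga\star\nu_p$ or of $\ga\star\nu_a$, according as $B(\ga)$ is $B_p$ or $B_a$. By \eqref{dist} and \eqref{weights}, conditionally on all earlier syllables and uniformly in $L$,
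\begin{equation}\label{prob}
\mathbb P(n_k=n)\asymp\kappa e^{-\kappa n},\qquad\mathbb P(n_k=-n)\ll e^{-n},\qquad\mathbb P(m_k=m)\asymp|m|^{-3}
\end{equation}
for $n\ge1$ and $m\ne0$. The conditional mean of $n_k-|m_k|$ is thus at least $c/\kappa-C$, with $c,C>0$ independent of $L$. Fix $L$ so large that this is at least $1$. From now on, constants may depend on $L$.

Define homomorphisms $\chi_1,\chi_2:\Delta\to\mathbb Z$ by
$$\chi_1(a)=\chi_1(p)=1,\qquad\chi_2(a)=1,\quad\chi_2(p)=0.$$
The variables $n_k-|m_k|$ have bounded moments of order $3/2$. By the strong law for martingale differences, $s_k=\sum_{i\le k}(n_i-|m_i|)\to\infty$ almost surely. On a prefix of $\omega$ ending inside $a^{n_{k+1}}p^{m_{k+1}}$, both $\chi_1$ and $\chi_2$ are at least $\min(s_k,s_{k+1})$. So almost surely
\begin{equation}\label{drift}
\chi_1,\chi_2\to+\infty\text{ along the prefixes of }\omega.
\end{equation}
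By the definition of $\nu_p$, it follows that $\nu_0$-almost every point has the form $\xi(\omega)$ for a word satisfying \eqref{drift}.

\begin{lem}\label{escape}
For $\nu_0$-a.e. $\xi=kP$, $k\in K$, the following holds. For every compact $C\subset\SL_3(\br)$, every $T$ and $i=1,2$, only finitely many $\ga\in\Delta\cap kA^+C$ satisfy $\chi_i(\ga)\le T$.
\end{lem}
\begin{proof}
Let $\xi=\xi(\omega)$ with $\omega$ as in \eqref{drift}, and let $\ga\in\Delta\cap kA^+C$. Write $\ga=uz$, where $u$ is the longest common prefix of $\ga$ and $\omega$. It suffices to bound the word length $|z|$.

Fix one point transverse to $\xi$ in each of $B_a$ and $B_p$, and let $x$ be the one in $B(\ga^{-1})$. Since $\ga\in kA^+C$, the pair $(\ga^{-1}\xi,\ga^{-1}x)$ lies in a fixed compact subset of $\F^{(2)}$. So the distance between its two entries is bounded below.

On the other hand, the reduced words $\ga^{-1}$ and $\ga^{-1}\omega$ both begin with $z^{-1}$. Write $z^{-1}=yg^\ell$, where $g\in\{a^{\pm1},p^{\pm1}\}$, $\ell\geq1$ and $g^\ell$ is the last syllable. Then both entries lie in
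$$y\bigcup_{\ell'\ge\ell}g^{\ell'}B(g).$$
The diameter of the union tends to $0$ as $\ell\to\infty$. The Lipschitz constant of $y$ on it is at most $1$, and tends to $0$ as $|y|\to\infty$. Hence $|z|$ is bounded.
\end{proof}

\begin{lem}\label{sum}
With $\wp(\ga)=e^{-\psi_t(\mu(\ga))}$, we have
$$\inf_{j\ge1}\sum_{\chi_2(\ga)=j}\wp(\ga)>0\qquad\text{and}\qquad\sum_{\chi_1(\ga)<0}\wp(\ga)=\infty.$$
\end{lem}
\begin{proof}
Let $\mathcal W$ be the set of reduced words which begin and end with $a^{\pm1}$. For $\ga\in\mathcal W$, summing over the completions of the last syllable gives
$$\mathbb P(\ga\text{ is a prefix of }\omega)\ll\wp(\ga).$$
By \eqref{drift}, for each $j\ge1$ there is almost surely a first prefix with $\chi_2=j$, and it lies in $\mathcal W$. This proves the first claim.

Let $\mathcal W_m=\{\ga\in\mathcal W:|\ga|<m/2\}$. By \eqref{prob}, the first $2k$ syllables of $\omega$ have expected total length $\ll k$. So for large $m$, with probability at least $1/2$, the number of prefixes of $\omega$ in $\mathcal W_m$ is $\gg m$. Hence $\sum_{\ga\in\mathcal W_m}\wp(\ga)\gg m$.

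Consider the words $\ga p^{-m}\ga'$ with $\ga,\ga'\in\mathcal W_m$. They have $\chi_1<0$. They are distinct for distinct triples $(m,\ga,\ga')$, because $p^{-m}$ is the unique longest syllable. By \eqref{dist}, $\wp(\ga p^{-m}\ga')\asymp\wp(\ga)m^{-3}\wp(\ga')$. Their total weight is therefore $\gg\sum_mm^{-3}m^2=\infty$.
\end{proof}

\subsection*{Proof of Theorem \ref{counter}}
Set
$$\Ga=\{(\ga,\ga')\in\Delta\times\Delta:\chi_1(\ga)+\chi_2(\ga')=0\},\qquad\psi=\psi_t\oplus\psi_t,\qquad\nu=\nu_0\otimes\nu_0.$$
The group $\Ga$ is discrete and contains $[\Delta,\Delta]\times[\Delta,\Delta]$. So it is Zariski dense, and its limit set is the square of that of $\Delta$. The measure $\nu$ is $(\Ga,\psi)$-conformal and supported on this set.

The subgroup generated by $(a,a^{-1})$, $(p,a^{-1})$ and $(e,p)$ maps onto both factors, and contains $(pa^{-1},e)$ and $(e,p)$. It therefore contains $\ker\chi_1\times\ker\chi_2$, and so equals $\Ga$.

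By Lemma \ref{sum},
$$\Po_\Ga(\psi)\ge\sum_{j\ge1}\Big(\sum_{\chi_1(\ga)=-j}\wp(\ga)\Big)\Big(\sum_{\chi_2(\ga')=j}\wp(\ga')\Big)=\infty.$$
Finally, let $kP$ and $k'P$ satisfy Lemma \ref{escape}, and let $C$ be compact. The functions $\chi_1$ on $\Delta\cap kA^+C$ and $\chi_2$ on $\Delta\cap k'A^+C$ are bounded below and have finite sublevel sets. So $\Ga\cap(kA^+C\times k'A^+C)$ is finite. Hence $(kP,k'P)\notin\La_c$, and $\nu(\La_c)=0$. \qed

\end{document}
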